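\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[a4paper,margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bydef}{\overset{\rm def}{=}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}
\title[Steepening of stable vortex patches]{Steepening of Stable Vortex Patches in the Two-Layer Quasi-Geostrophic and Euler Equations}
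\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Circular vortex patches are nonlinearly stable when perturbations are measured by their area. Computations going back to Deem and Zabusky suggest that small smooth waves on their boundaries nevertheless steepen and break. We prove the steepening for the two-layer quasi-geostrophic system, for all values of its parameters. The vortex made of two equal, aligned discs admits analytic perturbations, arbitrarily small in any $C^k$ norm, whose boundaries stay arbitrarily close to the circle until their slope reaches a universal constant. For the planar Euler equations, we prove the corresponding instability for every positive, decreasing, piecewise constant radial vortex with at least two steps. There, a perturbation of size $\eps$ steepens within a time $O(\eps^{-1}\log\frac1\eps)$.

The mechanism is a Kelvin wave that rotates at the speed of the fluid on one of the contours and creates an attracting stagnation point on it. The momentum of a short wave packet placed there grows exponentially. A nonlinear correction of its wave action, built from the energy, grows much more slowly for as long as the slope is small. These two facts contradict an interpolation inequality.
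\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We are concerned with the two-layer quasi-geostrophic system
\begin{equation}\label{EQ}\tag{QS2L}
\left\{
\begin{aligned}
&\partial_t\omega_i+\nabla^\perp\psi_i\cdot\nabla\omega_i=0,\qquad i\in\{1,2\},\quad (t,x)\in\R^+\times\R^2,\\
&\omega_1=\Delta\psi_1+\lambda^2(\psi_2-\psi_1),\qquad \omega_2=\Delta\psi_2+\delta\lambda^2(\psi_1-\psi_2),
\end{aligned}\right.
\end{equation}
in which $\delta>0$ compares the depths of the layers and $\lambda>0$ measures their coupling. Its solutions with $\omega_1=\omega_2$ are those of the Euler equations
\begin{equation}\label{E}\tag{E}
\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \Delta\psi=\omega .
\end{equation}
Data in $L^1\cap L^\infty$ generate a unique global solution, which is transported by its flow. This is Yudovich's theorem \cite{Y} for \eqref{E}, and it was proved for \eqref{EQ} by Hassainia and Houamed \cite[Theorem 1.1]{HH}. In particular, patches $\omega_i=\one_{D_i(t)}$ remain patches. Concentric discs $\D_{b}=\{|x|<b\}$ give stationary solutions.

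Deem and Zabusky \cite{DZ} found numerically that waves on the boundary of a circular patch can behave in two ways. Some rotate rigidly and are called V-states. Others steepen, break and shed filaments. The first behavior is now well understood. V-states were constructed for \eqref{E} by Burbea \cite{B}, continued globally in \cite{HMW}, and recently obtained with corners in \cite{HTZ}; see the surveys \cite{Ga,Hm}. For \eqref{EQ} they were computed in \cite{PZF,P} and constructed in \cite{HH}, by bifurcation from two discs.

Much less is known about the second behavior. Dritschel \cite{D1} argued that even very gentle waves eventually break. Amplitude equations for this process are derived in \cite{BH,CDG}, but they are meant for small slopes. The difficulty is that discs are \emph{stable}: conservation of angular momentum keeps a perturbed patch close to the disc in area for all time \cite{WP,SV,D2}, and there is no growing mode. For smooth vorticities, instability in strong norms comes from the shear between neighboring streamlines \cite{K}, and much more is now known \cite{AS,CZ}. A circular contour, however, is a single streamline and does not feel that shear. The classical growth results for patches start from an unstable equilibrium \cite{GHS}, use a solid wall \cite{KL}, exploit limited regularity \cite{KLuo}, or take data that are close to an equilibrium only in area \cite{CJ,DEJ}.

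The question we address is whether the boundary of a stable patch can reach a slope of order one, starting from a perturbation that is small together with all its derivatives.

\begin{defin}[Slope and steepening time]
A domain has \emph{slope at most $\sigma$} if it is of the form $\{re^{\ii\theta}:0\le r<R(\theta)\}$, where $\log R$ is $\sigma$-Lipschitz. Given a patch solution $(D_i(t))_i$, we denote by $T_\sigma$ the supremum of the times $T$ such that every $D_i(t)$, $0\le t\le T$, has slope at most $\sigma$. For $t<T_\sigma$, the displacement of $\partial D_i(t)$ from a circle of radius $b_i$ is recorded by
\[
h_i(t,\theta)\bydef\tfrac12\big(R_i(t,\theta)^2-b_i^2\big).
\]
\end{defin}

\begin{defin}[$\sigma$-unstable discs]
The discs $(\D_{b_i})_i$ are \emph{$\sigma$-unstable} if, for every $k\in\mathbb N$, there is $C>0$ with the following property. For every small $\eps>0$, there are trigonometric polynomials $h_i(0)$ of zero mean such that
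\[
\norm{h_i(0)}_{C^k}\le C\eps,\qquad T_\sigma\le \frac C\eps\log\frac1\eps,\qquad \sup_{t<T_\sigma}\norm{h_i(t)}_{L^\infty}\le C\eps .
\]
\end{defin}

Thus the initial boundaries are analytic and enclose the same areas as the discs. The slope exceeds $\sigma$ although the displacement has remained of order $\eps$. In the statements below, $\sigma_*>0$ is an absolute constant.

\begin{thm}[Steepening in the two-layer model]\label{thm:QG}
Let $\delta,\lambda,b_2>0$. There are $m_0\in\mathbb N$ and radii $b_1^{(m)}<b_2$, $m\ge m_0$, converging to $b_2$, such that each stationary solution $(\one_{\D_{b_1^{(m)}}},\one_{\D_{b_2}})$ of \eqref{EQ} is $\sigma_*$-unstable. The perturbations can be taken $m$-fold symmetric.
\end{thm}

Because the threshold does not depend on $m$, it passes to the basic vortex of the model.

\begin{cor}[Instability of the aligned Rankine vortex]\label{cor}
Let $\delta,\lambda,b>0$. For every $k\in\mathbb N$ and $\eta>0$, there is a patch solution of \eqref{EQ} with analytic initial boundaries such that, for $i\in\{1,2\}$,
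\[
\norm{R_i(0)-b}_{C^k}\le\eta,\qquad T_{\sigma_*}<\infty,\qquad \sup_{t<T_{\sigma_*}}\norm{R_i(t)-b}_{L^\infty}\le\eta .
\]
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:QG} with $b_2=b$. Choose $m$ so that $b-b_1^{(m)}\le\eta/4$, and then $\eps$ small.
\end{proof}

For the Euler equations, no condition on the radii is needed. Here the patch solutions are $\omega=\sum_i\kappa_i\one_{D_i(t)}$.

\begin{thm}[Steepening for the Euler equations]\label{thm:E}
Let $J\ge2$, $0<b_1<\dots<b_J$ and $\kappa_1,\dots,\kappa_J>0$. The stationary solution $\sum_{i=1}^J\kappa_i\one_{\D_{b_i}}$ of \eqref{E} is $\sigma$-unstable, with
\[
\sigma=\frac{\kappa_J}{\kappa_1+\dots+\kappa_J}\,\sigma_* .
\]
\end{thm}

All these vortices are stable in area. Indeed, $\delta\norm{h_1}_{L^2}^2+\norm{h_2}_{L^2}^2$ is conserved by \eqref{EQ}, and $\sum\kappa_i\norm{h_i}_{L^2}^2$ by \eqref{E}. We know of no earlier proof that a stable patch equilibrium in the plane, without forcing, is unstable in the Lipschitz norm under perturbations that are small in $C^\infty$.

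\begin{rem}
Euler contours stay smooth for all time \cite{Ch,BC}. In Theorem \ref{thm:E}, the slope at time $T_\sigma$ is therefore exactly $\sigma$, while the displacement is $O(\eps)$. Hence the curvature is at least of order $1/\eps$. Moreover, taking $\kappa_1=\kappa_2=\frac12$ and $b_1$ close to $b_2$ gives the analogue of Corollary \ref{cor}, with threshold $\sigma_*/2$, for the Rankine vortex within the class of vorticities $\frac12(\one_{D_1}+\one_{D_2})$.
\end{rem}

\begin{rem}
The theorems describe the onset of filamentation, up to a small but fixed slope. They do not show that the contour overturns. They also do not cover perturbations of the Rankine vortex for \eqref{E} that keep a single contour. We return to these points in Section \ref{sec:end}.
\end{rem}

\subsubsection*{Ideas of the proof}
With two contours or more, a Kelvin wave may rotate at exactly the speed of the fluid on the outer contour. For \eqref{EQ}, this means that one of the bifurcation speeds of \cite{HH} meets the accumulation point of the other family of speeds. For \eqref{E}, it always happens at wavenumber one, for the neutral mode familiar from \cite{SR}; compare the experiments discussed in \cite{JD}, where an interior vortex makes the edge of a patch break. Such a wave, of amplitude $\eps$, extends to an approximate V-state of arbitrarily high order. Its outer contour carries a stagnation point where lengths contract at a rate $s\simeq\eps$.

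We add a very small, rapidly oscillating perturbation $\zeta$. A weighted $L^2$ norm of $\zeta$, squared, then grows at a rate close to $s$. This is an escape function argument, of the kind used in \cite{CSR} and, for a quasilinear equation, in \cite{MM}. The use of a high-order approximate solution goes back to Grenier \cite{Gr}.

The main point is to follow $\zeta$ beyond the weakly nonlinear regime, with no information other than a bound on the slope. The linearized flow conserves the wave action $\norm\zeta_{\dot H^{-1/2}}^2$ up to a rate $O(\eps^2)$. The nonlinear terms change it at a rate that is not small with $\eps$. Using the energy, we build a corrected action whose rate of change is only $O(s\sqrt\sigma)$ when the slope is at most $\sigma$. The $L^2$ norm then outgrows the bound $\norm\zeta_{L^2}^3\lesssim\sigma\norm\zeta_{\dot H^{-1/2}}^2$, which is absurd.

\subsubsection*{Structure of the paper}
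Section \ref{sec:tools} puts both equations in a common form and states a general instability criterion, Theorem \ref{thm:crit}. Section \ref{sec:modes} checks its hypotheses and deduces Theorems \ref{thm:QG} and \ref{thm:E}. The criterion is proved in Sections \ref{sec:approx} and \ref{sec:steep}.

\section{Functional tools and building blocks}\label{sec:tools}

We write $C_0$ for absolute constants. Constants written $C$, or implicit in $\lesssim$ and $O(\cdot)$, may depend on the model, the discs, $m$ and $k$, but not on $\eps$ or $t$. The parameter $\eps$ is always small in terms of all these quantities. On functions of zero mean on $\T=\R/2\pi\mathbb Z$, we denote by $|\partial|^{-1}$ the Fourier multiplier $|n|^{-1}$, and we set $\cH=\partial_\theta|\partial|^{-1}$.

\subsection{A common formulation}
Let
\[
N_0(x)=\frac1{2\pi}\log|x|,\qquad N_\mu(x)=-\frac1{2\pi}K_0(\mu|x|)
\]
be the fundamental solutions of $\Delta$ and $\Delta-\mu^2$. We consider $J$ domains, where $D_i$ is transported by $\nabla^\perp\psi_i$ and
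\[
\psi_i=\sum_{j=1}^JG_{ij}*\one_{D_j}.
\]
Each $G_{ij}$ is a linear combination of $N_0$ and $N_\mu$, and
\begin{equation}\label{kernels}
G_{ii}=\kappa_i\big((1-\alpha_i)N_0+\alpha_iN_\mu\big),\qquad d_iG_{ij}=d_jG_{ji},
\end{equation}
for some $\kappa_i,d_i>0$ and $\alpha_i\in[0,1]$. For \eqref{E}, we have $G_{ij}=\kappa_jN_0$ and $d_i=\kappa_i$. For \eqref{EQ}, we have $\mu=\lambda\sqrt{1+\delta}$, $\kappa_i=1$, $(d_1,d_2)=(\delta,1)$ and, by \cite[Section 2.2]{HH},
\begin{equation}\label{QGstream}
\psi_1=N_0*\omega_1-\frac{Z*(\omega_1-\omega_2)}{1+\delta},\qquad
\psi_2=N_0*\omega_2+\frac{\delta\, Z*(\omega_1-\omega_2)}{1+\delta},\qquad Z\bydef N_0-N_\mu .
\end{equation}
We fix radii $b_1<\dots<b_J$. Rescaling space, time and the weights does not affect slopes, so we assume that
\[
b_J=\kappa_J=d_J=1 .
\]

We use the coordinates $(\theta,\rho)$, with $\rho=|x|^2/2$, in which $dx=d\theta\,d\rho$. Set $\rho_i=b_i^2/2$, so that $D_i=\{\rho<\rho_i+h_i(\theta)\}$. Work in a frame rotating with angular velocity $\Omega$, and test the transport equation against functions that depend only on $\theta$ near $\partial D_i$. As long as the $h_i$ are Lipschitz in $\theta$, this gives
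\begin{equation}\label{contour}
\partial_th_i=-\partial_\theta\Big[(\psi_i-\Omega\rho)\big(t,\theta,\rho_i+h_i(t,\theta)\big)\Big].
\end{equation}
Since $\nabla\psi_i$ is bounded and continuous, $h_i$ is then Lipschitz in $t$ as well, and \eqref{contour} holds almost everywhere. No further regularity of the solution will be used.

\subsection{Potentials of nearly circular domains}
Let $\bar h=(\bar h_i)_i$ be trigonometric polynomials of bounded degree with small coefficients. Denote by $\bar D_i$ and $\bar\psi_i$ the corresponding domains and stream functions. Let $X_i(\theta,y)$ be the point with polar angle $\theta$ and $\rho=\rho_i+\bar h_i(\theta)+y$. These coordinates also satisfy $dx=d\theta\,dy$.

\begin{lem}\label{lem:smooth}
There is $y_0>0$ such that $\bar\psi_i\circ X_i$ is $C^\infty$ in $\theta$, $y$ and the coefficients of $\bar h$, on each of the sets $0\le y\le y_0$ and $-y_0\le y\le0$.

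Moreover, for $\zeta$ of zero mean,
\begin{equation}\label{layer}
\int_\T G_{ij}\big(X_i(\theta,0)-X_j(\eta,0)\big)\zeta(\eta)\,d\eta=-\one_{i=j}\frac{\kappa_i}2|\partial|^{-1}\zeta+\int_\T S_{ij}(\theta,\eta)\zeta(\eta)\,d\eta ,
\end{equation}
where the Fourier coefficients of $S_{ij}$ satisfy
\begin{equation}\label{Sbound}
|\widehat S_{ij}(n,n')|\lesssim(1+|n|)^{-3}(1+|n+n'|)^{-10}.
\end{equation}
The same bound holds for their derivatives with respect to the coefficients of $\bar h$. In particular, $S_{ij}$ maps $H^{-1/2}(\T)$ into $H^{5/2}(\T)\subset C^1(\T)$.
\end{lem}

\begin{proof}
The contributions of $j\ne i$ are smooth, because the contours are separated. For $j=i$ and $a\in\{0,\mu\}$, take a smooth family of diffeomorphisms $\Xi$ that map $\D_{b_i}$ onto $\bar D_i$ and equal $X_i(\theta,\rho-\rho_i)$ near the circle. Then $\varphi=N_a*\one_{\bar D_i}$ satisfies
\[
\varphi(\Xi(x))=\int_{\D_{b_i}}N_a\big(\Xi(x)-\Xi(x')\big)\det D\Xi(x')\,dx' .
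\]
Differentiate in the parameters, or in $\theta$ after rotating $x'$ together with $x$. The resulting kernels are $O(1+|\log|x-x'||)$, with $x$-gradients $O(|x-x'|^{-1})$. So all these derivatives are $C^1$ in $x$. On each side of the contour, the equation $(\Delta-a^2)\varphi=\one_{\bar D_i}$ can be solved for $\partial_y^2(\varphi\circ X_i)$, and the remaining derivatives follow by induction.

Next, the series for $K_0$ gives $G_{ii}(x)=\frac{\kappa_i}{2\pi}(1+|x|^2A(|x|^2))\log|x|+B(|x|^2)$, with $A,B$ entire. The quotient of $X_i(\theta,0)-X_i(\eta,0)$ by $e^{\ii\theta}-e^{\ii\eta}$ is smooth and does not vanish. Finally, convolution with $\frac1{2\pi}\log|2\sin\frac\theta2|$ is the operator $-\frac12|\partial|^{-1}$. Thus \eqref{layer} holds with
\[
S_{ii}=A_1(\theta,\eta)\sin^2\tfrac{\theta-\eta}2\,\log\big|\sin\tfrac{\theta-\eta}2\big|+B_1(\theta,\eta),
\]
where $A_1,B_1$ are smooth in all variables. The Fourier coefficients of $\sin^2\frac\theta2\log|\sin\frac\theta2|$ are $O(|n|^{-3})$, and \eqref{Sbound} follows.
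\end{proof}

\subsection{An interpolation inequality}
The following estimate is of a known type, and the proof follows \cite{L}.

\begin{lem}\label{lem:interp}
If $\zeta$ has zero mean on $\T$ and $\norm{\zeta'}_{L^\infty}\le\ell$, then
\[
\int_\T|\zeta|^3\le C_0\,\ell\int_\T\zeta\,|\partial|^{-1}\zeta,\qquad \norm\zeta_{L^\infty}^4\le C_0\,\ell\int_\T|\zeta|^3 .
\]
\end{lem}

\begin{proof}
Let $\zeta_\tau$ be the mollification of $\zeta$ at scale $\tau>0$ by a smooth probability density $\phi$ supported in $[-1,1]$. Then $|\zeta-\zeta_\tau|\le\ell\tau$, so $\{|\zeta|>2\ell\tau\}\subset\{|\zeta_\tau|>\ell\tau\}$. By Chebyshev's inequality,
\[
\int_\T|\zeta|^3=24\ell^3\int_0^\infty\tau^2\big|\{|\zeta|>2\ell\tau\}\big|\,d\tau\le24\ell\int_0^\infty\norm{\zeta_\tau}_{L^2}^2d\tau
=C_0\ell\sum_{n\ne0}|\hat\zeta(n)|^2\int_0^\infty|\hat\phi(n\tau)|^2d\tau .
\]
The last integral equals $C_0/|n|$. For the second inequality, note that $|\zeta|\ge\frac12\norm\zeta_{L^\infty}$ on an arc of length $\norm\zeta_{L^\infty}/\ell$.
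\end{proof}

\subsection{An instability criterion}
Let $\psi_i^0$ be the stream functions of the discs, and let $\Omega_i=\partial_\rho\psi_i^0(\rho_i)$ be the angular velocity of the fluid on the $i$-th circle. For $n\ge1$ and $v\in\R^J$, define the radial profiles $\Phi_i^{n,v}$ and the matrix $M_n$ by
\[
\Phi^{n,v}_i(r)\bydef\sum_jv_j\int_\T G_{ij}(r-b_je^{\ii\eta})\cos(n\eta)\,d\eta,\qquad
(M_nv)_i\bydef(\Omega_i-\Omega_J)v_i+\Phi_i^{n,v}(b_i).
\]
When $\Omega=\Omega_J$, the linearization at $h=0$ of the bracket in \eqref{contour} sends $v\cos n\theta$ to $M_nv\cos n\theta$. By \eqref{kernels}, $M_n$ is symmetric for the scalar product $\sum d_iv_iv_i'$.

\begin{defin}[Critical mode]
An integer $m\ge1$ is a \emph{critical mode} of the discs if:
\begin{enumerate}
\item[(C1)] $\Omega_i\ne\Omega_J$ for all $i<J$;
\item[(C2)] $\ker M_m$ is spanned by a vector $v\ne0$, and $M_{jm}$ is invertible for all $j\ge2$;
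\item[(C3)] the number $u\bydef v_J\,\partial_\rho^2\psi_J^0+\partial_\rho\Phi_J^{m,v}$, evaluated on the unit circle, is not zero.
\end{enumerate}
\end{defin}

In (C3), the limits may be taken from inside or from outside, since the two terms have opposite jumps $-v_J$ and $v_J$.

\begin{thm}\label{thm:crit}
There is an absolute constant $\sigma_*>0$ with the following property. If the discs have a critical mode $m$, then they are $(\sigma_*/\Lambda)$-unstable, with $m$-fold symmetric perturbations, where
\[
\Lambda\bydef\max\big(1,\norm{\Delta\psi_J^0}_{L^\infty}\big).
\]
\end{thm}

\section{Critical modes}\label{sec:modes}

For $r,t>0$, write $r_<=\min(r,t)$ and $r_>=\max(r,t)$, and set
\[
g_n(r,t)=\frac1{2n}\Big(\frac{r_<}{r_>}\Big)^n,\qquad k_n(r,t)=I_n(\mu r_<)K_n(\mu r_>).
\]
The classical addition formulas, recalled in \cite[Section 4.2]{HH}, state that $\int_\T N_a(r-te^{\ii\eta})\cos(n\eta)\,d\eta$ equals $-g_n(r,t)$ for $a=0$ and $-k_n(r,t)$ for $a=\mu$.

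\subsection{The two-layer model and proof of Theorem \ref{thm:QG}}
Here $J=2$, $b_2=1$ and $b_1=b\in[\frac12,1)$. Set $\Gamma_n=g_n-k_n$. Since $\Delta Z=-\mu^2N_\mu$, we have
\begin{equation}\label{Gamma}
\Gamma_n(r,r')=\mu^2\int_0^\infty g_n(r,t)k_n(t,r')\,t\,dt>0 .
\end{equation}
Thus $k_n<g_n\le\frac1{2n}$. Inserting this in \eqref{Gamma} gives $\Gamma_n(r,r')=O(n^{-3})$, uniformly for $r,r'\le1$ and $n\ge3$. In this subsection, the implicit constants depend only on $\delta$ and $\mu$.

\subsubsection*{Choice of the radius}
The kernel $Z$ is of class $C^1$. Its convolution with arc length on the unit circle equals $I_0(\mu r)K_0(\mu)$ for $r\le1$. Since $\omega_2-\omega_1$ is the indicator of an annulus of width $1-b$, \eqref{QGstream} gives, as $b\to1$,
\begin{equation}\label{dOmega}
\Omega_1-\Omega_2=(c+o(1))(1-b),\qquad \Omega_2=\tfrac12+o(1),\qquad c\bydef\mu I_1(\mu)K_0(\mu)>0 .
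\end{equation}
It also gives
\[
M_n=\begin{pmatrix}\Omega_1-\Omega_2-\frac1{2n}&0\\0&-\frac1{2n}\end{pmatrix}
+\frac1{1+\delta}\begin{pmatrix}\Gamma_n(b,b)&-\Gamma_n(b,1)\\-\delta\Gamma_n(b,1)&\delta\Gamma_n(1,1)\end{pmatrix}.
\]
For large $n$, the entry $(M_n)_{22}$ is negative and
\[
\frac{\det M_n}{(M_n)_{22}}=\Omega_1-\Omega_2-\frac1{2n}+O(n^{-3}).
\]
For large $m$, this quantity with $n=m$ changes sign as $1-b$ runs from $\frac1{4cm}$ to $\frac1{cm}$. Let $b=b_1^{(m)}$ be one of its zeros in that range. Then $\Omega_1-\Omega_2=\frac1{2m}+O(m^{-3})$, which gives (C1). For $n=jm$ with $j\ge2$, the same quantity is at least $\frac1{4m}-O(m^{-3})>0$. So (C2) holds, with $v_1=1$ and $v_2=O(m^{-2})$.

\subsubsection*{Verification of (C3)}
We take limits from inside. The profile $\Phi=\Phi_2^{m,v}$ is
\[
\Phi(r)=-v_2g_m(r,1)-\frac\delta{1+\delta}\big(\Gamma_m(r,b)-v_2\Gamma_m(r,1)\big),
\]
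and $\Phi(1)=(M_mv)_2=0$. At $r=1^-$, the function $(\partial_r-m)g_m(r,t)$ equals $-t^m$ for $t<1$ and vanishes for $t\ge1$. By \eqref{Gamma},
\[
\Phi'(1^-)=(\partial_r-m)\Phi(1^-)=\frac{\delta\mu^2}{1+\delta}\int_0^1t^{m+1}\big(k_m(t,b)-v_2k_m(t,1)\big)\,dt .
\]
For $1-\frac1m\le t\le1$, we have $k_m(t,b)=g_m(t,b)-O(m^{-3})\gtrsim m^{-1}$, because $1-b\lesssim m^{-1}$. The term containing $v_2$ contributes $O(m^{-4})$. Hence $\Phi'(1^-)\gtrsim m^{-2}$.

Next, $-\mu^2N_\mu$ is a probability density, and
\[
\Delta\psi_2^0=\one_{\D_1}-\frac\delta{1+\delta}(-\mu^2N_\mu)*\one_{\D_1\setminus\D_b}.
\]
It follows that $\Lambda=1$, and that $\Delta\psi_2^0(1^-)=1+o(1)$ as $m\to\infty$. With \eqref{dOmega}, we obtain $\partial_\rho^2\psi_2^0=\Delta\psi_2^0-2\Omega_2=o(1)$ at $r=1^-$. Therefore $u=\Phi'(1^-)+o(m^{-2})>0$ for large $m$. So $m$ is a critical mode, and Theorem \ref{thm:QG} follows from Theorem \ref{thm:crit}. \qed

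\subsection{The Euler equations and proof of Theorem \ref{thm:E}}
We show that $m=1$ is critical. The angular velocity $\Omega^0(r)=r^{-1}\partial_r\psi^0$ is constant for $r\le b_1$, and its derivative is negative for $r>b_1$. This gives (C1). Since $J\ge2$, the function
\[
Y(r)\bydef r\big(\Omega^0(r)-\Omega_J\big)
\]
is positive on $(0,1)$, with $Y(1)=0$ and $Y'(1^-)<0$.

All the profiles $\Phi_i^{n,v}$ are equal to $\Phi=-\sum_j\kappa_jv_jg_n(\cdot,b_j)$, and $\Phi$ solves
\[
(r\Phi')'-\frac{n^2}r\Phi=\sum_j\kappa_jv_j\delta_{b_j}.
\]
Suppose that $M_nv=0$. The last row says that $\Phi(1)=0$. Hence $\Phi$ vanishes for $r\ge1$, and $v_J=-\Phi'(1^-)$. The other rows say that $v_j=-\Phi(b_j)/(\Omega_j-\Omega_J)$, so that
\begin{equation}\label{rayleigh}
(r\Phi')'-\frac{n^2}r\Phi+\sum_{j<J}\frac{\kappa_j\Phi(b_j)}{\Omega_j-\Omega_J}\,\delta_{b_j}=0\quad\text{on }(0,1).
\end{equation}
Near $0$ we have $\Phi=cr^n$, and $c$ determines $\Phi$ and $v$. Conversely, a solution of \eqref{rayleigh} of this form with $\Phi(1)=0$ defines an element of $\ker M_n$.

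Differentiating $\Delta\psi^0=\sum\kappa_j\one_{\D_{b_j}}$ in $r$ shows that $Y$ solves \eqref{rayleigh} with $n=1$. Thus $\ker M_1$ is a line, spanned by a vector with $v_J=-Y'(1^-)>0$.

Now let $n\ge2$, and suppose that $c>0$. Let $r_0\le1$ be the first positive zero of $\Phi$. The Wronskian $r(\Phi'Y-\Phi Y')$ has no jumps, and integrating its derivative gives
\[
0\ge r_0\Phi'(r_0^-)Y(r_0)=(n^2-1)\int_0^{r_0}\Phi Y\,\frac{dr}r>0 .
\]
This contradiction proves (C2).

Finally, outside the unit disc we have $\Phi=0$ and $\partial_\rho\psi^0=\Omega_J/(2\rho)$. So $u=-2\Omega_Jv_J\ne0$. In our normalization $\Lambda=\sum\kappa_i$, and Theorem \ref{thm:E} follows from Theorem \ref{thm:crit}. \qed

\section{Approximate V-states and their perturbations}\label{sec:approx}

From now on, $m$ is a critical mode. Changing the sign of $v$, we assume that $u>0$, and we set
\[
s\bydef mu\eps .
\]

\subsection{Approximate V-states}

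\begin{prop}\label{prop:approx}
Let $M\ge4$. There are $\Omega=\Omega_J+O(\eps^2)$ and
\[
\bar h=\eps v\cos m\theta+\sum_{l=2}^{M-1}\eps^lh^{(l)},
\]
where the $h^{(l)}$ are $\frac{2\pi}m$-periodic trigonometric polynomials of zero mean, such that, for $|y|\le y_0$,
\begin{equation}\label{taylor}
(\bar\psi_i-\Omega\rho)\big(X_i(\theta,y)\big)=c_i+e_i(\theta)+U_i(\theta)y+q_i(\theta,y).
\end{equation}
Here $c_i$ is a constant and $\norm{e_i}_{C^1}\lesssim\eps^M$. In every $C^l$ norm,
\begin{equation}\label{U}
U_i=\Omega_i-\Omega_J+\eps u_i\cos m\theta+O(\eps^2),\qquad u_J=u .
\end{equation}
Moreover,
\begin{equation}\label{q}
|q_i|\lesssim y^2,\qquad|\partial_\theta q_i|\lesssim\eps y^2,\qquad|q_J|\le C_0\Lambda y^2 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:smooth}, the value of the left-hand side of \eqref{taylor} at $y=0$ has a Taylor expansion in $\bar h$. Its terms are multilinear, and they commute with rotations and reflections. So they map even trigonometric polynomials to even trigonometric polynomials, whose frequencies are sums of the input frequencies.

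Put $\Omega=\Omega_J+\sum_{l=1}^{M-2}\eps^l\Omega^{(l)}$. The term of order $\eps$ vanishes because $M_mv=0$. Up to a constant, the term of order $\eps^l$, for $2\le l<M$, is
\[
L_0h^{(l)}-\Omega^{(l-1)}v\cos m\theta+f^{(l)} .
\]
Here $L_0$ acts by $M_n$ on $\cos n\theta$, and $f^{(l)}$ is a finite combination of the functions $\cos jm\theta$, $j\ge1$, determined by the previous steps. For $j\ge2$, we cancel the coefficient of $\cos jm\theta$ by inverting $M_{jm}$. For $j=1$, the range of the symmetric matrix $M_m$ is the orthogonal complement of $v$. We choose $\Omega^{(l-1)}$ to remove the component along $v$, and then solve for $h^{(l)}$. Since $f^{(2)}$ contains only the frequency $2m$, we get $\Omega^{(1)}=0$. This proves the bound on $e_i$.

We take $U_i$ to be the $y$-derivative at $y=0$, which exists because $\bar\psi_i$ is $C^1$. Away from the circles, $\partial_\eps\bar\psi_i|_{\eps=0}=\Phi_i^{m,v}\cos m\theta$. By Lemma \ref{lem:smooth}, this identity and its derivatives extend to each side of the circle. Therefore
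\[
\partial_\eps U_i|_{\eps=0}=\big(v_i\,\partial_\rho^2\psi_i^0+\partial_\rho\Phi_i^{m,v}\big)\cos m\theta ,
\]
which is \eqref{U}.

The first two bounds in \eqref{q} follow from Taylor's formula on each side, since there is no dependence on $\theta$ when $\eps=0$. For the last one, use $\Delta\psi_J^0=2\partial_\rho\psi_J^0+2\rho\,\partial_\rho^2\psi_J^0$ and $2|\partial_\rho\psi_J^0|\le\Lambda$. These give $|\partial_\rho^2\psi_J^0|\le\Lambda/\rho$.
\end{proof}

\subsection{The equation for the perturbation}
Let $h$ be a Lipschitz solution of \eqref{contour}, with the above value of $\Omega$. Assume that it is $\frac{2\pi}m$-periodic and has zero mean. These properties are preserved in time, by uniqueness and incompressibility. Set $\zeta=h-\bar h$, and suppose that $\zeta$ is uniformly small. Let $w_i=\one_{D_i}-\one_{\bar D_i}$, and let $\nu_i$ be its linearization:
\[
\int g\,w_i\,dx=\int_\T\int_0^{\zeta_i(\theta)}g(X_i(\theta,y))\,dy\,d\theta,\qquad
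\int g\,d\nu_i=\int_\T g(X_i(\theta,0))\,\zeta_i(\theta)\,d\theta .
\]
Both have total mass zero. By \eqref{taylor}, equation \eqref{contour} becomes
\begin{equation}\label{zeta}
\partial_t\zeta=-\partial_\theta\big(L\zeta+F+e\big).
\end{equation}
By \eqref{layer}, the linear part is
\[
(L\zeta)_i=U_i\zeta_i+\sum_j(G_{ij}*\nu_j)(X_i(\cdot,0))=U_i\zeta_i-\frac{\kappa_i}2|\partial|^{-1}\zeta_i+(S\zeta)_i .
\]
The nonlinear part is
\[
F_i=q_i(\theta,\zeta_i)+\sum_jF_{ij},\qquad
F_{ij}=(G_{ij}*w_j)(X_i(\theta,\zeta_i))-(G_{ij}*\nu_j)(X_i(\theta,0)).
\]
The operator $L$ is symmetric for $\langle f,g\rangle=\sum_id_i\int_\T f_ig_i$.

With $Q_i(\theta,y)=\int_0^yq_i(\theta,y')\,dy'$, the relative energy is
\begin{equation}\label{energy}
\cE\bydef\sum_id_i\int_\T\Big(\tfrac12U_i\zeta_i^2+Q_i(\theta,\zeta_i)\Big)d\theta+\frac12\sum_{i,j}d_i\int w_i\,G_{ij}*w_j\,dx=\tfrac12\langle L\zeta,\zeta\rangle+\cC .
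\end{equation}
The second equality defines the remainder $\cC$. The gradient of $\cE$ is $L\zeta+F$, so that
\begin{equation}\label{dE}
\frac{d\cE}{dt}=-\langle L\zeta+F,\partial_\theta e\rangle .
\end{equation}
The wave action, the momenta and the cubic moments of the perturbation are
\[
\cN\bydef\langle\zeta,|\partial|^{-1}\zeta\rangle,\qquad P_i\bydef\int_\T\zeta_i^2,\qquad\cT_i\bydef\int_\T|\zeta_i|^3 .
\]

\subsection{Linear conservation of the wave action}
We set
\begin{equation}\label{Ltilde}
\widetilde L\bydef L+\tfrac12|\partial|^{-1},\qquad\text{so that}\qquad
(\widetilde L\zeta)_i=U_i\zeta_i+\frac{1-\kappa_i}2|\partial|^{-1}\zeta_i+(S\zeta)_i .
\end{equation}
The middle term vanishes for $i=J$. The next lemma requires no non-resonance condition. It uses only that all the weights $d_i$ are positive.

\begin{lem}\label{lem:linear}
If $\zeta$ is $\frac{2\pi}m$-periodic and has zero mean, then
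\[
|\langle\widetilde L\zeta,\cH\zeta\rangle|\lesssim\eps^2\cN,\qquad
\Big|\int_\T\chi\,\zeta_i\,\cH\zeta_i\Big|\lesssim\norm\chi_{C^{10}}\cN .
\]
\end{lem}

\begin{proof}
In Fourier variables, $\langle\widetilde Lf,g\rangle=\sum a_{ij}(n,n')\hat f_i(n)\hat g_j(n')$, with $a_{ij}(n,n')=a_{ji}(n',n)$. By symmetry,
\[
\langle\widetilde L\zeta,\cH\zeta\rangle=\frac\ii2\sum(\operatorname{sgn}n+\operatorname{sgn}n')\,a_{ij}(n,n')\,\hat\zeta_i(n)\hat\zeta_j(n').
\]
Only nonzero multiples $n,n'$ of $m$ with the same sign contribute, and for these $|n+n'|\ge2m$. At $\eps=0$, rotation invariance forces $a_{ij}(n,n')=0$ unless $n+n'=0$. The first $\eps$-derivative at $\eps=0$ depends linearly and equivariantly on $v\cos m\theta$, so it vanishes unless $n+n'=\pm m$. By \eqref{Sbound} and the smoothness of $U_i$, the contributing coefficients therefore satisfy
\[
|a_{ij}(n,n')|\lesssim\eps^2|n+n'|^{-10}\le\eps^2|n|^{-5}|n'|^{-5}.
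\]
The first estimate follows from the Cauchy--Schwarz inequality. The second is proved in the same way, using $|\hat\chi(n+n')|\lesssim\norm\chi_{C^{10}}|n+n'|^{-10}$.
\end{proof}

\section{Nonlinear steepening}\label{sec:steep}

Let $\sigma=\sigma_*/\Lambda$, where $\sigma_*\le\frac1{20}$ will be fixed at the end. Until Section \ref{sec:proof}, we work on a time interval on which
\begin{equation}\label{standing}
\norm{\partial_\theta\zeta_i}_{L^\infty}\le2\sigma\quad\text{for all }i,\qquad\cN\le\eps .
\end{equation}
Lemma \ref{lem:interp} and H\"older's inequality then give
\begin{equation}\label{interp}
\cT_i\lesssim\cN,\qquad P_i\lesssim\cN^{2/3},\qquad\norm{\zeta_i}_{L^\infty}\lesssim\cN^{1/4}.
\end{equation}
The size of the nonlinear effects on the $i$-th contour will be measured by
\[
\cK_i\bydef\Lambda\cT_i+\sqrt{\cT_i\cN}.
\]
By Lemma \ref{lem:interp} again, $\cK_i\lesssim\cN$ and
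\begin{equation}\label{KJ}
\cK_J\le C_0\sqrt{\sigma_*}\,\cN .
\end{equation}

\subsection{Estimates of the nonlinear terms}
For a function $\chi$ on $\T$, set
\[
[\chi]\bydef m\norm\chi_{L^\infty}+\norm{\chi'}_{L^\infty}+m^{-1}\norm{\chi''}_{L^\infty}.
\]

\begin{prop}\label{prop:NL}
Under \eqref{standing}, for every smooth $\chi$,
\begin{gather}
\norm{F_i}_{L^1}\lesssim\cN^{7/12},\qquad\norm{F_i}_{L^2}\lesssim\cN^{3/16}P_i^{1/2}+\cN^{2/3},\label{NL1}\\
\Big|\int_\T\partial_\theta(\chi\zeta_i)\,F_i\Big|\le[\chi]\big(C_i\cK_i+C\cN^{7/6}\big),\label{NL2}\\
|\cC|\le\sum_iC_i\cK_i+C\cN^{7/6}.\label{NL3}
\end{gather}
Here $C_i\le C$ for all $i$, and $C_J$ is an absolute constant.
\end{prop}

\begin{proof}
We treat the three kinds of terms in turn. If $q(\theta,y)$ is $C^1$ and $Q=\int_0^yq$, then integration by parts gives
\begin{equation}\label{ibp}
\int_\T\partial_\theta(\chi\zeta_i)\,q(\theta,\zeta_i)=\int_\T\Big(\chi'\,(yq-Q)-\chi\,\partial_\theta Q\Big)(\theta,\zeta_i).
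\end{equation}

\subsubsection*{The shear}
By \eqref{q} and \eqref{interp}, the function $q_i(\theta,\zeta_i)$ satisfies \eqref{NL1}. By \eqref{q} and \eqref{ibp}, its contribution to \eqref{NL2} is at most $C_i[\chi]\Lambda\cT_i$. The contribution of $Q_i$ to $\cC$ is at most $C_i\Lambda\cT_i$. For $i=J$ the constants are absolute, because the constant in the bound on $\partial_\theta q_J$ is multiplied by $\eps$.

\subsubsection*{Interaction of different contours}
Let $j\ne i$. For small $y$, set $\Phi=(G_{ij}*w_j)\circ X_i$ and $\Phi_\flat=(G_{ij}*\nu_j)\circ X_i$. The kernel is smooth at these distances, so
\[
\norm{\Phi_\flat}_{C^2}\lesssim\cN^{1/2},\qquad\norm{\Phi-\Phi_\flat}_{C^2}\lesssim P_j\lesssim\cN^{2/3}.
\]
Write
\[
F_{ij}=(\Phi-\Phi_\flat)(\theta,0)+\tilde q(\theta,\zeta_i),\qquad\tilde q(\theta,y)=\Phi(\theta,y)-\Phi(\theta,0).
\]
Then $|\tilde q|+|\partial_\theta\tilde q|\lesssim\cN^{1/2}|y|$, and therefore $\norm{F_{ij}}_{L^2}\lesssim\cN^{2/3}$.

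In \eqref{NL2}, we integrate the first part by parts and use the duality between $H^{-1/2}$ and $H^{1/2}$. We estimate the second part by \eqref{ibp}. Both are $O([\chi]\cN^{1/2}\cN^{2/3})$. Similarly,
\[
\int w_i\,G_{ij}*w_j\,dx-\int G_{ij}*\nu_j\,d\nu_i=\int_\T\zeta_i\,(\Phi-\Phi_\flat)(\theta,0)\,d\theta+\int_\T\int_0^{\zeta_i}\tilde q\,dy\,d\theta=O(\cN^{7/6}).
\]

\subsubsection*{Self-interaction: pointwise bound}
By \eqref{kernels}, it suffices to treat $G_{ii}=N_a$, with $a\in\{0,\mu\}$. We drop the index $i$ from $\zeta,w,\nu,X$. We have
\[
F_{ii}(\theta)=\int_\T\int_0^{\zeta(\eta)}\Big[N_a\big(X(\theta,\zeta(\theta))-X(\eta,y)\big)-N_a\big(X(\theta,0)-X(\eta,0)\big)\Big]dy\,d\eta .
\]
The two arguments of $N_a$ have moduli $\gtrsim|\theta-\eta|$, where the distance is taken on $\T$. They differ by $O(|\zeta(\theta)|+|\zeta(\eta)|)$. Since $|\nabla N_a(x)|\le(2\pi|x|)^{-1}$ and $\log(1+z)\lesssim z^{3/4}$,
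\begin{equation}\label{holder}
|F_{ii}(\theta)|\lesssim\int_\T|\zeta(\eta)|\,\frac{(|\zeta(\theta)|+|\zeta(\eta)|)^{3/4}}{|\theta-\eta|^{3/4}}\,d\eta .
\end{equation}
Hence $\norm{F_{ii}}_{L^1}\lesssim P_i^{7/8}$ and $\norm{F_{ii}}_{L^2}\lesssim\norm\zeta_{L^\infty}^{3/4}P_i^{1/2}$. With \eqref{interp}, this completes the proof of \eqref{NL1}.

\subsubsection*{Self-interaction: energy}
Let $\norm g_a^2=\int(|\nabla g|^2+a^2g^2)\,dx$, and set $\varphi=N_a*w$ and $\varphi_\flat=N_a*\nu$. For a test function $g$, Taylor's formula and the Cauchy--Schwarz inequality give
\[
\Big|\int gw\,dx-\int g\,d\nu\Big|=\Big|\int_\T\int_0^{\zeta}(\zeta-y)\,\partial_y(g\circ X)\,dy\,d\theta\Big|\le C_i\,\cT_i^{1/2}\norm{\nabla g}_{L^2}.
\]
The trace theorem gives $|\int g\,d\nu|\le C_i\,\cN^{1/2}\norm{\nabla g}_{L^2}$. For $i=J$ both constants are absolute, since the contour is $C^1$-close to the unit circle. By duality,
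\begin{equation}\label{phi}
\norm{\varphi-\varphi_\flat}_a\le C_i\,\cT_i^{1/2},\qquad\norm{\varphi_\flat}_a\le C_i\,\cN^{1/2}.
\end{equation}
As $\int\varphi w\,dx=-\norm\varphi_a^2$ and $\int\varphi_\flat\,d\nu=-\norm{\varphi_\flat}_a^2$, the contribution to $\cC$ is at most $C_i\cK_i$. This completes the proof of \eqref{NL3}.

\subsubsection*{Self-interaction: stress}
Define a function $f$ on $\R^2$ by
\[
f(X(\theta,y))=\chi(\theta)\,y\,\vartheta(4my/\rho_i),
\]
and $f=0$ elsewhere. Here $\vartheta\in C_c^\infty(-1,1)$ is fixed and equals $1$ near $0$. Then $\norm{\nabla^2f}_{L^\infty}\le C_i[\chi]$, with $C_J$ absolute. The cutoff equals $1$ on the support of $w$, by \eqref{interp}. There, in the coordinates $(\theta,y)$,
\[
\nabla^\perp\varphi\cdot\nabla f=\chi'y\,\partial_y\varphi-\chi\,\partial_\theta\varphi .
\]
Integrating the first term by parts in $y$ and the second in $\theta$, we find
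\[
\int w\,\nabla^\perp\varphi\cdot\nabla f\,dx=\int_\T\partial_\theta(\chi\zeta)\,\varphi(X(\theta,\zeta))\,d\theta .
\]
On the other hand, $w=\Delta\varphi-a^2\varphi$ with $\varphi\in W^{2,2}_{\rm loc}$, and $\int\varphi\,\nabla^\perp\varphi\cdot\nabla f\,dx=0$. Another integration by parts yields
\begin{equation}\label{stress}
\int_\T\partial_\theta(\chi\zeta)\,\varphi(X(\theta,\zeta))\,d\theta=-\int\nabla^2f\,(\nabla\varphi,\nabla^\perp\varphi)\,dx .
\end{equation}
Apply \eqref{stress} to $\tau\zeta$, divide by $\tau^2$ and let $\tau\to0$. By \eqref{holder} and \eqref{phi}, the limit is the same identity with $\varphi_\flat(X(\theta,0))$ on the left and $\varphi_\flat$ on the right. Subtracting the two identities and using \eqref{phi},
\[
\Big|\int_\T\partial_\theta(\chi\zeta)\,F_{ii}\Big|\le C_i[\chi]\,\norm{\varphi-\varphi_\flat}_a\big(\norm\varphi_a+\norm{\varphi_\flat}_a\big)\le C_i[\chi]\,\cK_i .
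\]
This completes the proof of \eqref{NL2}.
\end{proof}

\subsection{Momentum and corrected action}

\begin{lem}\label{lem:virial}
If $\norm\chi_{C^{10}}\lesssim1$, then under \eqref{standing},
\[
\frac d{dt}\int_\T\chi\zeta_i^2=\int_\T(\chi'U_i-\chi U_i')\,\zeta_i^2+O\big(\cN+\eps^M\cN^{1/3}\big).
\]
\end{lem}

\begin{proof}
By \eqref{zeta}, the left-hand side equals $2\int_\T\partial_\theta(\chi\zeta_i)(L\zeta+F+e)_i$. The term $U_i\zeta_i$ gives the main term. The terms containing $|\partial|^{-1}$, $S$ and $F$ are $O(\cN)$, by Lemma \ref{lem:linear}, Lemma \ref{lem:smooth} and \eqref{NL2}, respectively. The term containing $e$ is $O(\eps^MP_i^{1/2})$.
\end{proof}

We now introduce the corrected action
\begin{equation}\label{A}
\cA\bydef\tfrac12\langle\widetilde L\zeta,\zeta\rangle-\cE=\tfrac14\cN-\cC .
\end{equation}
The second expression shows that $\cA$ is close to $\frac14\cN$. The first shows that it varies slowly. Indeed, the energy is almost conserved, and on the outer contour $\widetilde L$ is the sum of a smoothing operator and of multiplication by the \emph{small} function $U_J$.

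\begin{lem}\label{lem:action}
Under \eqref{standing},
\[
\Big|\frac{d\cA}{dt}\Big|\le C_0\,s\,\cK_J+C\Big(\eps^2\cN+\eps^M\cN^{1/3}+\cN^{13/12}\Big)+C\sum_{i<J}\Big(\cK_i+\cN^{3/16}P_i+\cN^{2/3}P_i^{1/2}\Big).
\]
\end{lem}

\begin{proof}
Insert $L=\widetilde L-\frac12|\partial|^{-1}$ in \eqref{zeta}, and use $\langle\widetilde L\zeta,\partial_\theta\widetilde L\zeta\rangle=0$. With \eqref{dE}, we obtain
\[
\frac{d\cA}{dt}=\tfrac12\langle\widetilde L\zeta,\cH\zeta\rangle+\langle\partial_\theta\widetilde L\zeta,F\rangle+\big\langle F-\tfrac12|\partial|^{-1}\zeta,\partial_\theta e\big\rangle .
\]
The first term is $O(\eps^2\cN)$ by Lemma \ref{lem:linear}. The last is $O(\eps^M\cN^{1/3})$ by \eqref{NL1}. We split the middle term according to \eqref{Ltilde}.

For the smoothing part, Lemma \ref{lem:smooth} and \eqref{NL1} give
\[
|\langle\partial_\theta S\zeta,F\rangle|\lesssim\cN^{1/2}\cN^{7/12}=\cN^{13/12}.
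\]
The part containing $|\partial|^{-1}$ is present only for $i<J$. It is bounded by $CP_i^{1/2}\norm{F_i}_{L^2}$, to which we apply \eqref{NL1}. For the part $U_i\zeta_i$, we use \eqref{NL2} with $\chi=U_i$. By \eqref{U}, we have $[U_i]\lesssim1$ and $[U_J]=3s+O(\eps^2)\le4s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}\label{sec:proof}

\subsubsection*{The initial data}
Given $k$, fix an integer $p\ge\max(23,2k+1)$, and apply Proposition \ref{prop:approx} with $M=2p+4$. Let $n_0$ be a multiple of $m$ in $[\eps^{-2},2\eps^{-2}]$. We take $h(0)=\bar h+\zeta(0)$, where
\[
\zeta_J(0,\theta)=\eps^p(1+\sin m\theta)\cos n_0\theta,\qquad\zeta_i(0)=0\quad\text{for }i<J .
\]
These data are $\frac{2\pi}m$-periodic trigonometric polynomials of zero mean, and $\norm{h(0)}_{C^k}\lesssim\eps$. Set
\[
V(t)\bydef\int_\T\sin(m\theta)\,\zeta_J(t,\theta)^2\,d\theta .
\]
A direct computation gives
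\[
V(0)=\pi\eps^{2p},\qquad\cN_0\bydef\cN(0)\simeq\eps^{2p+2}.
\]
We also define
\[
T\bydef\frac1s\log\frac1{\cN_0}\lesssim\frac1\eps\log\frac1\eps,\qquad E(t)\bydef\cN_0\,e^{st/4}.
\]
For $t\le T$, we have $\cN_0\le E\le\cN_0^{3/4}$. Our choices of $p$ and $M$ therefore ensure that
\begin{equation}\label{small}
E^{1/12}\lesssim\eps^3,\qquad\eps^ME^{1/3}\lesssim\eps^2E .
\end{equation}

For $t<T_\sigma$, each $D_i(t)$ has slope at most $\sigma$ and the same area as $\D_{b_i}$. Thus $R_i\le b_ie^{\pi\sigma}$, and $|\partial_\theta h_i|\le\sigma e^{2\pi\sigma}\le\frac32\sigma$. The first condition in \eqref{standing} then holds for small $\eps$.

\subsubsection*{The action grows slowly}
We claim that
\begin{equation}\label{claim}
\cN(t)\le2E(t)\qquad\text{for all }t\le T\text{ with }t<T_\sigma .
\end{equation}
By continuity, it is enough to prove this on an interval $[0,t_1]$ on which $\cN\le4E$. On such an interval, \eqref{standing} holds.

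First let $i<J$. We apply Lemma \ref{lem:virial} with $\chi=U_i$, for which the main term vanishes. By (C1) and \eqref{U}, the function $U_i$ has constant sign and is bounded away from zero. Since $\zeta_i(0)=0$,
\[
P_i(t)\lesssim\int_0^tE(t')\,dt'\lesssim\eps^{-1}E(t).
\]
It follows that $\cT_i\le\norm{\zeta_i}_{L^\infty}P_i\lesssim\eps^{-1}E^{5/4}$. By \eqref{small},
\[
\cK_i+\cN^{3/16}P_i+\cN^{2/3}P_i^{1/2}\lesssim\eps^{-1}E^{13/12}\lesssim\eps^2E .
\]
The inner contours are thus negligible. Combining \eqref{KJ}, \eqref{NL3}, \eqref{small} and Lemma \ref{lem:action}, we obtain
\[
|\cC|\le\big(C_0\sqrt{\sigma_*}+C\eps^2\big)E,\qquad\Big|\frac{d\cA}{dt}\Big|\le\big(C_0\sqrt{\sigma_*}\,s+C\eps^2\big)E .
\]
We now fix $\sigma_*\le\frac1{20}$ so that $C_0\sqrt{\sigma_*}\le\frac1{200}$. This is an absolute constant. Since $s=mu\eps$ with $u>0$, we have $|\cC|\le E/100$ and $|d\cA/dt|\le sE/100$ for small $\eps$. Integrating and using \eqref{A},
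\[
\frac{\cN(t)}4\le\frac{\cN_0}4+|\cC(0)|+|\cC(t)|+\frac s{100}\int_0^tE\le\Big(\frac14+\frac6{100}\Big)E(t).
\]
This proves \eqref{claim}.

\subsubsection*{The momentum grows fast}
Take $\chi=\sin m\theta$. By \eqref{U}, $U_J=\frac sm\cos m\theta+O(\eps^2)$, so
\[
\chi'U_J-\chi U_J'=s\cos^2m\theta+s\sin^2m\theta+O(\eps^2)\ge\tfrac34s .
\]
Since $P_J\ge V$, Lemma \ref{lem:virial}, \eqref{small} and \eqref{claim} give
\[
\frac{dV}{dt}\ge\tfrac34sP_J-CE\ge\tfrac34sV-C\cN_0e^{st/4}.
\]
Hence, for $t\le T$ with $t<T_\sigma$,
\[
V(t)\ge e^{3st/4}\Big(V(0)-\frac{C\cN_0}s\Big)\ge e^{3st/4}\big(\pi\eps^{2p}-C\eps^{2p+1}\big)\ge\cN_0\,e^{3st/4}.
\]

\subsubsection*{Conclusion}
Suppose that $T_\sigma>T$. At time $T$, the last inequality, \eqref{interp} and \eqref{claim} yield
\[
\cN_0^{1/4}\le V(T)\le P_J(T)\lesssim\cN(T)^{2/3}\lesssim\cN_0^{1/2}.
\]
This is false for small $\eps$. Hence $T_\sigma\le T\lesssim\eps^{-1}\log\frac1\eps$. Finally, for $t<T_\sigma$, \eqref{interp} and \eqref{claim} give $\norm{\zeta(t)}_{L^\infty}\lesssim\cN_0^{3/16}\lesssim\eps$, and so $\norm{h(t)}_{L^\infty}\lesssim\eps$. The discs are therefore $(\sigma_*/\Lambda)$-unstable. \qed

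\section{Endnote}\label{sec:end}

We have shown that stability in area does not prevent perturbations that are small in $C^\infty$ from reaching a slope of order one. This holds for the aligned Rankine vortex of \eqref{EQ}, and for all decreasing staircase vortices of \eqref{E} with at least two steps. For \eqref{EQ}, it also describes the dynamics at radii where a bifurcation speed of \cite{HH} meets an accumulation point of the spectrum. There, V-states exist to every order in the amplitude, and perturbations of them smaller than any given power of the amplitude can steepen.

Three questions remain open. The first is whether the contour goes on to overturn. Our corrected action grows slowly only while the slope is small, so a further idea is needed.

The second concerns a single Euler contour. If a simply connected V-state has a smooth boundary and $\Omega\ne\frac12$, Hopf's lemma excludes stagnation points on that boundary. The contraction would thus have to be produced by a background that is unsteady in every rotating frame.

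The third concerns two discs of arbitrary radii in \eqref{EQ}. Higher-order resonances may make all such pairs unstable, on time scales much longer than $\eps^{-1}\log\frac1\eps$.

\end{document}
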